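\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[On scattering below the critical regularity for gKdV]{On scattering below the critical regularity for the generalized Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove large data scattering for the defocusing, mass-supercritical generalized Korteweg--de Vries equation below the scaling-critical regularity. The data need only be square integrable, with either half a power of decay or one derivative at $+\infty$. We show that every limit of smooth solutions conserves mass, has locally finite energy at positive times, and scatters in $L^2$. For localized data of any size in the critical Sobolev space, we obtain a unique global solution which decays in $L^\infty$ like $|t|^{-\frac13}$. The main tool is a monotonicity formula that interpolates between the mass and the energy.
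\end{abstract}

\maketitle

\section{Introduction}
\noindent We consider the long-time behavior of the defocusing {\em generalized Korteweg--de Vries equation}:
\begin{equation}\label{gKdV}\tag{gKdV}
\begin{cases}
\partial_t u+\partial_x^3u-\partial_x u^{k+1}=0,\\
u(0,x)=u_0(x).
\end{cases}
\end{equation}
Throughout, $u$ is real-valued and $k\geq6$ is even. Smooth solutions conserve the mass and the energy,
\[
M(u)=\int_\R u^2\,dx,\qquad E(u)=\int_\R e(u)\,dx,\qquad e(u)=\tfrac12u_x^2+\tfrac1{k+2}u^{k+2}.
\]
The rescaling $u\mapsto\lambda^{\frac2k}u(\lambda^3t,\lambda x)$ maps solutions to solutions and leaves the $\dot H^{s_k}$ norm unchanged, where $s_k=\frac12-\frac2k>0$. Thus the energy is subcritical and the mass is {\em supercritical}.

We begin by collecting the known global results.

\begin{theorem}[Well-posedness and scattering]\label{known}
\leavevmode
\begin{enumerate}
\item[(i)] Sufficiently small data in $\dot H^{s_k}$ lead to global solutions that scatter in $\dot H^{s_k}$ \cite{KPV93}.
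\item[(ii)] The equation is globally well-posed in $H^s$ for $s>\frac{4(k-1)}{5k}$ \cite{FLP}.
\item[(iii)] Every solution with data in $H^1$ scatters in $H^1$ \cite{FLPV}.
\end{enumerate}
\end{theorem}

For the mass-critical power $k=4$, scattering of all $L^2$ solutions is a theorem of Dodson \cite{Dodson}. Kowalski and Shan \cite{KS} recently showed that the solutions in (i) inherit the pointwise decay of the Airy evolution:
\begin{equation}\label{KS}
\|u(t)\|_{L^\infty}\leq C\big(\|u_0\|_{\dot H^{s_k}}\big)|t|^{-\frac13}\|u_0\|_{L^1}\qquad(k\geq8).
\end{equation}
For $4\le k<8$ they require more regularity.

All of these results lie at or above the critical regularity, where the perturbative theory ends. One may ask whether the dispersive behavior of \eqref{gKdV} ends there as well. Our main theorem shows that it does not.

We measure the data by
\[
\cA(f)=M(f)+\min\Big\{\int_0^\infty xf^2\,dx,\ \int_0^\infty e(f)\,dx\Big\}.
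\]
Schwartz data lead to global solutions that remain Schwartz in $x$ \cite{Kato,KPV93}; we call these {\em Schwartz solutions}. A {\em regularization} of $u_0$ is a sequence of Schwartz solutions $u^n$ with
\[
u^n(0)\to u_0\ \text{ in }L^2\qquad\text{and}\qquad A:=\sup_n\cA(u^n(0))<\infty.
\]
Every $u_0$ with $\cA(u_0)<\infty$ has one: truncate $u_0$ smoothly and convolve with a bump supported in $[-\frac1n,0]$.

\begin{theorem}\label{main}
Fix $k\geq6$ even and $u_0\in L^2(\R)$ with $\cA(u_0)<\infty$. Every regularization of $u_0$ has a subsequence that converges in $C([0,T];L^2)$ for all $T>0$. Every such limit $u$ solves \eqref{gKdV} in the sense of distributions and satisfies $M(u(t))=M(u_0)$ for all $t\geq0$. Moreover:
\begin{enumerate}
\item[(i)] For $t>0$ and $V\geq1\vee t^{-1}$,
\[
\int_{-Vt}^\infty e(u(t))\,dx\lesssim VA.
\]
\item[(ii)] For every $V\geq1$, we have $\sup_{x\geq-Vt}|u(t,x)|\to0$ as $t\to\infty$.
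\item[(iii)] There exists $u_+\in L^2(\R)$ such that
\[
\lim_{t\to\infty}\big\|u(t)-e^{-t\partial_x^3}u_+\big\|_{L^2}=0.
\]
\end{enumerate}
\end{theorem}

There is no restriction on the size of the data or on the power $k$, and no positive regularity is assumed. For example, the theorem covers every compactly supported $L^2$ function, including singularities $|x|^{-\gamma}$ with $\frac2k<\gamma<\frac12$, which are stronger than scaling allows. It also covers every $L^2$ function that is $H^1$ near $+\infty$ (after a translation). To our knowledge, it is the first scattering theorem for \eqref{gKdV} with general large data below the critical regularity.

At the critical regularity itself, the same method gives a unique solution and the linear rate of decay, without the smallness assumption behind \eqref{KS}.

\begin{theorem}\label{critical}
Fix $k\geq6$ even and $u_0\in H^{s_k}(\R)$ with $|x|^{\frac12}u_0\in L^2$. Then \eqref{gKdV} has a unique global solution
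\[
u\in C\big(\R;H^{s_k}\big)\cap L^5_xL^{10}_t\cap L_x^{\frac{5k}4}L_t^{\frac{5k}2},
\]
and $u$ scatters in $H^{s_k}$ as $t\to\pm\infty$. If in addition $xu_0\in L^2$, then there are $C$ and $T$, depending on $u_0$, such that
\[
\|u(t)\|_{L^\infty}\leq C|t|^{-\frac13}\qquad\text{for }|t|\geq T.
\]
\end{theorem}

We do not prove uniqueness or a rate of decay in Theorem \ref{main}. Nor do we remove the localization hypothesis from Theorem \ref{critical}.

Both theorems rest on the following observation. For every speed $V\geq 1$, a smoothed version of
\begin{equation}\label{heuristic}
\int_{x<-Vt}u^2\,dx+\frac6V\int_{x>-Vt}e(u)\,dx
\end{equation}
is nonincreasing in time, up to an integrable error. For the Airy evolution this is easy to see. A wave packet of unit mass and frequency $\xi$ travels left with speed $3\xi^2$. It contributes $1$ to \eqref{heuristic} on one side of the line $x=-Vt$ and $3\xi^2/V$ on the other, and it can only cross toward the smaller value. The defocusing nonlinearity turns out to respect this monotonicity. As $V$ varies, \eqref{heuristic} controls the mass at frequencies above $V^{\frac12}$, so it prevents any loss of mass to infinite frequency. Its dissipation shows that the solution becomes outgoing. In these respects it substitutes for the pseudoconformal law of the nonlinear Schr\"odinger equation.

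Weak solutions of KdV-type equations with $L^2$ data, and the smoothing produced by weights at $+\infty$, go back to Kato \cite{Kato}, Kruzhkov and Faminskii \cite{KF}, and Ginibre, Tsutsumi, and Velo \cite{GTV}. The propagation of regularity from a right half-line is studied in \cite{ILP}. Lemmas \ref{kato} and \ref{speed} below are of this classical kind. Localized combinations of mass and energy were used by Martel, Merle, and Tsai \cite{MMT} for solitons, along lines moving to the right.

The positivity behind \eqref{heuristic} is a local form of an inequality of Tao \cite{Tao}, who showed that the center of energy outruns the center of mass. Tao's inequality drives the rigidity arguments of \cite{Dodson,FLPV} and their recent extension to fractional dispersion \cite{CLS}. Our way of using it is closer to the propagation estimates of Graf \cite{Graf} and to the Morawetz arguments of Nakanishi \cite{Nak} and of Dodson and Murphy \cite{DM}. We use neither concentration compactness nor Theorem \ref{known}(ii)--(iii). The last step in the proof of Theorem \ref{critical} uses the vector field of Hayashi and Naumkin \cite{HN}.

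\subsection*{Notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $k$; further dependencies appear as subscripts or are stated in the text. We write $a\vee b$ and $a\wedge b$ for the maximum and minimum. Throughout,
\[
p=k+1\geq7,\qquad U(t)=e^{-t\partial_x^3},\qquad J_t=x-3t\partial_x^2=U(t)\,x\,U(-t).
\]
For $\lambda\in2^{\mathbb Z}$, the multiplier $P_{\leq\lambda}$ has a smooth even symbol with values in $[0,1]$, equal to $1$ for $|\xi|\leq\lambda$ and to $0$ for $|\xi|\geq2\lambda$. We set $P_{>\lambda}=1-P_{\leq\lambda}$, $P_\lambda=P_{\leq\lambda}-P_{\leq\lambda/2}$, and $u_\lambda=P_\lambda u$. Forward and backward mixed norms on $I\times\R$ are denoted by $L^q_tL^r_x(I)$ and $L^q_xL^r_t(I)$, and
\[
S(I)=L_x^{\frac{5k}4}L_t^{\frac{5k}2}(I).
\]

\section{Preliminaries}
This section contains the local conservation laws and the linear estimates that we need.

\subsection{Local conservation laws}
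For a Schwartz solution $u$, let $\rho=u^2$, $e=e(u)$, and
\[
j=3u_x^2+\tfrac{2p}{p+1}u^{p+1},\qquad \kappa=\tfrac32u_{xx}^2+2pu^{p-1}u_x^2+\tfrac12u^{2p}.
\]
As $p$ is odd, $j\sim e\geq0$ and $\kappa\geq0$. A direct computation gives $\rho_t+\rho_{xxx}=j_x$ and $e_t+e_{xxx}=\kappa_x$. Hence, for smooth weights $\varphi(t,x)$ of polynomial growth,
\begin{equation}\label{laws}
\begin{aligned}
\frac d{dt}\int\varphi\rho\,dx&=\int(\varphi_t+\varphi_{xxx})\rho-\varphi_xj\,dx,\\
\frac d{dt}\int\varphi e\,dx&=\int(\varphi_t+\varphi_{xxx})e-\varphi_x\kappa\,dx.
\end{aligned}
\end{equation}
We measure the mass far from the origin by
\[
\mu_R(t)=\int\Big(1\wedge\frac{|x|}R\Big)\rho(t,x)\,dx.
\]

\begin{lemma}[Kato smoothing]\label{kato}
Let $u$ be a Schwartz solution with $\cA(u(0))\leq A$. For $T>0$ and $R\geq1\vee T$,
\begin{align}
\frac1R\int_0^T\!\!\int_{|x|\leq3R}e\,dx\,dt&\lesssim\mu_R(0)+\mu_R(T)+R^{-2}A,\label{kato1}\\
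\int_0^T\!\!\int_{x\geq R}e\,dx\,dt&\lesssim(1+T)A,\label{kato2}\\
\int_{x\geq R}\rho(T)\,dx&\leq\int_{x\geq R/2}\rho(0)\,dx+CR^{-2}A.\label{kato3}
\end{align}
In particular,
\begin{equation}\label{kato4}
\int_0^T\!\!\int_{x\geq-3R}e\,dx\,dt\lesssim RA.
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{laws} with nondecreasing weights. For \eqref{kato1}, take the weight $\varphi(x/R)$ in the mass identity, where $\varphi$ is odd, $\varphi'\in C_c^\infty$, and $\varphi'=1$ on $[-3,3]$. Then $|\varphi(y)|\lesssim1\wedge|y|$, and the third derivative contributes $O(TR^{-3}A)$.

Next let $\theta$ increase smoothly from $0$ on $(-\infty,\frac12]$ to $1$ on $[1,\infty)$. The weight $\theta(x/R)$ in the mass identity gives \eqref{kato3}.

If $\int_0^\infty x\rho(0)\,dx\leq A$, the weight $\int_0^x\theta(y/R)\,dy$ in the mass identity gives \eqref{kato2}. Otherwise $\int_0^\infty e(0)\,dx\leq A$. Then the weight $\theta(x/R)$ in the energy identity, together with \eqref{kato1}, gives for $t\leq T$
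\[
\int_{x\geq R}e(t)\,dx\leq A+CR^{-3}\int_0^T\!\!\int_{|x|\leq R}e\,dx\,dt\lesssim A,
\]
and \eqref{kato2} follows again. Finally, \eqref{kato1} and \eqref{kato2} imply \eqref{kato4}.
\end{proof}

The next lemma says that, up to exponentially small errors, influence travels to the right at finite speed. Nothing is assumed to the left of $x_0$.

\begin{lemma}[One-sided finite speed]\label{speed}
Let $u,v$ be Schwartz solutions with $|u|,|v|\leq B$ on $[t_0,t_1]\times[x_0,\infty)$ and $u(t_0)=v(t_0)$ on $[x_0,\infty)$. Then for $t\in[t_0,t_1]$ and $d\geq1$,
\[
\int_{x\geq x_0+d}|u(t)-v(t)|^2\,dx\leq \exp\big(C_B(t-t_0)-d\big).
\]
\end{lemma}

\begin{proof}
We may take $x_0=0$. The difference $z=u-v$ solves $z_t+z_{xxx}=(Wz)_x$ with $W=\frac{u^p-v^p}{u-v}\geq0$, and $W\lesssim B^{k}$ for $x\geq0$. Let $\varphi=\theta(x)\exp(x)$ with $\theta$ as above, so that $\varphi'\geq\varphi$ and $\varphi'''\leq\varphi+C\mathbf 1_{[0,1]}$. Then
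\begin{align*}
\frac d{dt}\int\varphi z^2\,dx&=\int\varphi'''z^2-3\varphi'z_x^2-2\varphi'Wz^2-2\varphi Wzz_x\,dx\\
&\leq\int\varphi'''z^2+\tfrac13\varphi W^2z^2\,dx\leq C_B\Big(1+\int\varphi z^2\,dx\Big),
\end{align*}
and Gronwall's inequality gives the claim.

To see that these integrals are finite, first use the bounded increasing weights $\varphi_\eps=\varphi/(1+\eps\exp(x))$ and write $-2\int\varphi_\eps Wzz_x=\int(\varphi_\eps W)_xz^2$. This bounds $\sup_t\int\varphi_\eps z^2$ and $\iint\varphi_\eps'z_x^2$ uniformly in $\eps$, with a constant that may depend on $\|W_x\|_{L^\infty}$. We may then let $\eps\to0$ in the integrated identity.
\end{proof}

\subsection{The Airy evolution}
We recall the following estimates from \cite{KPV91,KPV93}:
\begin{gather}
\big\||\partial_x|^\alpha U(t)f\big\|_{L^\infty}\lesssim|t|^{-\frac{1+\alpha}3}\|f\|_{L^1},\qquad0\leq\alpha\leq\tfrac12,\label{disp}\\
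\|U(t)f\|_{L^6_tL^\infty_x}+\big\||\partial_x|^{\frac16}U(t)f\big\|_{L^6_{t,x}}\lesssim\|f\|_{L^2},\label{strich}\\
\big\||\partial_x|^{1-\frac5q}U(t)f\big\|_{L^q_xL^r_t}\lesssim\|f\|_{L^2},\qquad\tfrac4q+\tfrac2r=1,\quad4\leq q\leq\infty.\label{back}
\end{gather}
Taking $r=\frac{5k}2$ in \eqref{back} and using Sobolev embedding in $x$ gives $\|U(t)f\|_S\lesssim\|f\|_{\dot H^{s_k}}$. We gather the norms we need into
\[
\|f\|_{X}=\|f\|_{L^\infty_tL^2_x}+\|f\|_{L^6_tL^\infty_x}+\|f\|_{L^5_xL^{10}_t}+\|f_x\|_{L^\infty_xL^2_t}+\big\||\partial_x|^{-s_k}f\big\|_{S}.
\]
By interpolation and Bernstein's inequality,
\begin{equation}\label{bern}
\|f\|_{L^8_{t,x}}\lesssim\|f\|_X,\qquad\|P_{\leq\lambda}f\|_{L^q_tL^r_x}\lesssim\lambda^{\frac12-\frac3q-\frac1r}\|f\|_X\quad\text{if }\tfrac3q+\tfrac1r\leq\tfrac12.
\end{equation}

\begin{lemma}[Inhomogeneous estimates]\label{linear}
If $f_t+f_{xxx}=\partial_xF_1+F_2+F_3$ on an interval $I\ni t_0$, then
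\[
\|f\|_{X(I)}\lesssim\|f(t_0)\|_{L^2}+\|F_1\|_{L^1_xL^2_t(I)}+\|F_2\|_{L^{5/4}_xL^{10/9}_t(I)}+\|F_3\|_{L^1_tL^2_x(I)}.
\]
\end{lemma}

This is standard. The contribution of $F_1$ to $\|f_x\|_{L^\infty_xL^2_t}$ is the inhomogeneous smoothing estimate of \cite{KPV93}. The other bounds follow from \eqref{strich}, \eqref{back}, duality, and the Christ--Kiselev lemma for mixed norms; see \cite{BP,MR}.

Outgoing data remain small under the Airy evolution at all later times:

\begin{lemma}[Outgoing data]\label{outgoing}
Let $\phi\in H^2$ be real and compactly supported, and let $t_0\geq1$. If $\|\phi\|_{H^1}\leq B$ and $\|3\phi''-\frac x{t_0}\phi\|_{L^2}\leq\delta$, then
\[
\sup_{t\geq t_0}\|U(t-t_0)\phi\|_{L^\infty}\lesssim_B(\delta+t_0^{-1})^{\frac18}.
\]
\end{lemma}

\begin{proof}
We may assume that $\eps:=\delta+t_0^{-1}\leq1$. Fix $t\geq t_0$ and let $f=U(t-t_0)\phi$. Since $\|J_tf\|_{L^2}=\|J_{t_0}\phi\|_{L^2}$, we have $\|3f''-\frac xtf\|_{L^2}\leq\delta$. The function $H=3(f')^2-\frac xtf^2$ is integrable, and
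\[
H'=2f'\big(3f''-\tfrac xtf\big)-\tfrac1tf^2.
\]
Therefore $\|H\|_{L^\infty}\leq\|H'\|_{L^1}\lesssim_B\eps$.

Let $|f|$ attain its maximum $m\lesssim B$ at $x_0$. As $f'(x_0)=0$, we find $\frac{|x_0|}tm^2\lesssim_B\eps$. Hence, for $\ell\geq1$ and $|x-x_0|\leq\ell$,
\[
3f'(x)^2\leq|H(x)|+\tfrac{|x_0|+\ell}tm^2\lesssim_B\eps\ell.
\]
Comparing $f(x_0)$ with the average of $f$ over this interval gives $m\lesssim_B\ell^{-\frac12}+\eps^{\frac12}\ell^{\frac32}$. Now take $\ell=\eps^{-\frac14}$.
\end{proof}

Such data generate small nonlinear solutions:

\begin{lemma}[Small amplitude solutions]\label{small}
For every $B>0$ there is $\delta_0(B)>0$ with the following property. If $v$ is a Schwartz solution with
\[
\|v(t_0)\|_{H^1}\leq B\qquad\text{and}\qquad\sup_{t\geq t_0}\|U(t-t_0)v(t_0)\|_{L^\infty}\leq\delta\leq\delta_0(B),
\]
then on $[t_0,\infty)\times\R$ we have $\|v\|_{L^\infty_{t,x}}\leq2\delta$ and $\|v\|_{L^\infty_tH^1_x}+\|v\|_{L^8_{t,x}}\lesssim B$.
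\end{lemma}

\begin{proof}
On $[t_0,t_1]$, set $m=\|v\|_{L^\infty_{t,x}}$ and $Y=\|v\|_{L^5_xL^{10}_t}+\|v_x\|_{L^5_xL^{10}_t}$. By H\"older's inequality,
\[
\|v^p\|_{L^1_xL^2_t}+\|\partial_xv^p\|_{L^1_xL^2_t}\lesssim m^{p-5}Y^5.
\]
Lemma \ref{linear} and the embedding $H^1\hookrightarrow L^\infty$ then give
\[
Y\leq\|v\|_X+\|v_x\|_X\lesssim B+m^{p-5}Y^5,\qquad m\leq\delta+Cm^{p-5}Y^5.
\]
As $p-5\geq2$, a continuity argument in $t_1$ and \eqref{bern} complete the proof.
\end{proof}

\section{Monotonicity estimates}
In this section, $u$ is a Schwartz solution with $\cA(u(0))\leq A$. No constant depends on any other norm of $u$. For $t>0$ we define
\[
D=3u_{xx}-\tfrac xtu=-\tfrac1tJ_tu.
\]

\begin{proposition}[Monotonicity]\label{mono}
Let $g\in C_c^\infty((-3,3))$ be nonnegative, and put
\[
a(r)=\int_r^\infty\sigma g(\sigma)\,d\sigma,\qquad b(r)=\int_r^\infty g(\sigma)\,d\sigma.
\]
For $V\geq1$, write $r=-\frac x{Vt}$ and
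\[
\cJ(t)=\int\tfrac6V\,b(r)\,e-a(r)\,\rho\,dx.
\]
Then, whenever $\frac1{2V}\leq t_1\leq t_2$,
\begin{equation}\label{mono1}
\cJ(t_2)+\frac1{3V^2}\int_{t_1}^{t_2}\!\!\int g(r)D^2\,dx\,\frac{dt}t\leq\cJ(t_1)+C_g\frac A{V^3t_1^2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $w=-\frac xt=Vr$, so that $D=3u_{xx}+wu$. We have $\partial_tr=-\frac rt$ and $\partial_xr=-\frac1{Vt}$. By \eqref{laws},
\begin{equation}\label{mono2}
\frac{d\cJ}{dt}=-\frac1{V^2t}\int g(r)\big[w^2\rho-w(j+6e)+6\kappa\big]\,dx+O_g(\mathcal E(t)),
\end{equation}
where
\[
\mathcal E(t)=\frac1{(Vt)^3}\int_{|x|\leq3Vt}\Big(\rho+\frac eV\Big)\,dx
\]
accounts for the third derivatives of the weights.

Let $\beta=\frac{p+3}{p+1}\leq\frac54$. Then $j+6e=6u_x^2+2\beta u^{p+1}$, and
\begin{align*}
D^2&=9u_{xx}^2-6wu_x^2+w^2u^2+3w\,\partial_x^2\rho,\\
u^pD&=wu^{p+1}-3pu^{p-1}u_x^2+\tfrac3{p+1}\partial_x^2u^{p+1}.
\end{align*}
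The bracket in \eqref{mono2} therefore equals
\begin{equation}\label{square}
\big(D^2-2\beta u^pD+3u^{2p}\big)+(12-6\beta)\,pu^{p-1}u_x^2-3w\,\partial_x^2\rho+\tfrac{6\beta}{p+1}\partial_x^2u^{p+1}.
\end{equation}
The first term is at least $(1-\frac{\beta^2}3)D^2\geq\frac13D^2$, and the second is nonnegative. In the last two terms we integrate by parts twice. Since
\[
|\partial_x^2(wg(r))|\lesssim_gV(Vt)^{-2}\qquad\text{and}\qquad|\partial_x^2g(r)|\lesssim_g(Vt)^{-2},
\]
they contribute $O_g(\mathcal E(t))$ to \eqref{mono2}.

It remains to integrate the error. For $T\geq\frac1{2V}$, mass conservation and \eqref{kato4} with $R=2VT$ give
\[
\int_T^{2T}\mathcal E(t)\,dt\lesssim\frac{TA}{(VT)^3}.
\]
Summing over $T=2^mt_1$, $m\geq0$, proves \eqref{mono1}.
\end{proof}

Fix once and for all a nonnegative $g_0\in C_c^\infty((1,2))$ with $\int\sigma g_0(\sigma)\,d\sigma=1$. With $g=g_0$, define
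\[
\cK_V(t)=M(u)+\cJ(t)=\int(1-a(r))\,\rho+\tfrac6V\,b(r)\,e\,dx.
\]
This is our smoothed version of \eqref{heuristic}. For $r\leq1$ we have $a=1$ and $\frac12\leq b\leq1$, while $a=b=0$ for $r\geq2$. Thus
\begin{equation}\label{sandwich}
\int_{x\leq-2Vt}\rho\,dx+\frac3V\int_{x\geq-Vt}e\,dx\leq\cK_V(t)\leq\int_{x\leq-Vt}\rho\,dx+\frac6V\int_{x\geq-2Vt}e\,dx.
\end{equation}

The following corollary bounds $\cK_V$ for all later times by the behavior of $u$ on an arbitrarily short initial interval.

\begin{corollary}\label{apriori}
Let $0<\tau\leq1$ and $R=V\tau\geq1$. Then
\begin{align}
\sup_{t\geq\tau}\cK_V(t)&\lesssim\sup_{0\le t\leq\tau}\int_{x\leq-R/2}\rho(t)\,dx+\frac1R\int_0^\tau\!\!\int_{|x|\leq2R}e\,dx\,dt+\frac AR\label{ap1}\\
&\lesssim\sup_{0\le t\leq\tau}\mu_R(t)+\frac AR.\label{ap2}
\end{align}
Moreover,
\begin{align}
\int_{x\geq-Vt}e(t)\,dx&\lesssim VA&&\text{for }V\geq1\vee t^{-1},\label{energy}\\
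\int_1^\infty\!\!\int_{|x|\leq Vt}D^2\,dx\,\frac{dt}t&\lesssim V^2A&&\text{for }V\geq1,\label{dissipation}\\
\|P_{>\lambda}u(t)\|_{L^2}^2&\lesssim\cK_{\lambda^2}(t)+\cK_{\lambda^2/4}(t)+\lambda^{-2}A&&\text{for }\lambda^2\geq4(1\vee t^{-1}).\label{tail}
\end{align}
\end{corollary}

\begin{proof}
Average \eqref{mono1} over $t_1\in[\frac\tau2,\tau]$. This gives
\[
\sup_{t\geq\tau}\cK_V(t)\leq\frac2\tau\int_{\tau/2}^\tau\cK_V(t)\,dt+CR^{-3}A.
\]
Now \eqref{ap1} follows from \eqref{sandwich} and \eqref{kato2}, and \eqref{ap2} follows from \eqref{kato1}. Taking $\tau=1\wedge t$ in \eqref{ap2} and using \eqref{sandwich} gives \eqref{energy}.

For \eqref{dissipation}, apply Proposition \ref{mono} with a function $g$ equal to $1$ on $[-1,1]$. By \eqref{energy} with $3V$ in place of $V$, we have $|\cJ(t)|\lesssim A$ for $t\geq1$.

For \eqref{tail}, let $\zeta$ be a smooth cutoff equal to $0$ for $x\leq-\lambda^2t$ and to $1$ for $x\geq-\lambda^2t/2$, with $|\zeta'|\lesssim1$. Then
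\[
\|P_{>\lambda}u\|_{L^2}\lesssim\|(1-\zeta)u\|_{L^2}+\lambda^{-1}\|\partial_x(\zeta u)\|_{L^2},
\]
and both terms are controlled by \eqref{sandwich}.
\end{proof}

\section{Spacetime bounds}
We now fix a regularization $u^n$ of $u_0$. We first show that it is compact, and then that its limits obey spacetime bounds in every cone $\{x\geq-Vt\}$.

\begin{proposition}[Compactness]\label{compact}
The sequence $u^n$ is precompact in $C([0,T];L^2)$ for every $T>0$. Every limit $u\in C([0,\infty);L^2)$ of a subsequence solves \eqref{gKdV} in the sense of distributions, conserves mass, and satisfies \eqref{energy} and \eqref{dissipation}. Moreover,
\begin{equation}\label{tight}
\lim_{V,\Lambda\to\infty}\ \sup_{t\geq1}\Big(\|u(t)\|_{L^2(|x|\geq Vt)}+\|P_{>\Lambda}u(t)\|_{L^2}\Big)=0.
\end{equation}
\end{proposition}

\begin{proof}
Let $h\in C_c^\infty$. By \eqref{kato4}, $u^n$ is bounded in $L^{p+1}([0,T]\times\operatorname{supp}h)$. The equation and H\"older's inequality therefore give
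\begin{equation}\label{weak}
\big|\langle u^n(t_2)-u^n(t_1),h\rangle\big|\lesssim_{h,T,A}|t_2-t_1|^{\frac1{p+1}}\qquad\text{for }t_1,t_2\in[0,T].
\end{equation}
By mass conservation,
\[
\|u^n(t)-h\|_{L^2}^2=\|u^n(0)-h\|_{L^2}^2-2\langle u^n(t)-u^n(0),h\rangle.
\]
The data $u^n(0)$ form a precompact set, so they can be approximated to any accuracy by finitely many such $h$. Hence
\begin{equation}\label{short}
\lim_{\tau\to0}\ \sup_n\sup_{0\leq t\leq\tau}\|u^n(t)-u^n(0)\|_{L^2}=0.
\end{equation}

Fix $\tau_0>0$, and apply \eqref{ap2} with $\tau\leq1\wedge\tau_0$. Since $\mu_R(0)\to0$ uniformly in $n$ as $R\to\infty$, we obtain
\[
\limsup_{V\to\infty}\ \sup_n\sup_{t\geq\tau_0}\cK_V[u^n](t)\lesssim\sup_n\sup_{0\leq t\leq\tau}\|u^n(t)-u^n(0)\|_{L^2}^2.
\]
The left side does not depend on $\tau$, so it vanishes by \eqref{short}. Combining this with \eqref{sandwich}, \eqref{tail}, and \eqref{kato3}, we conclude that
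\begin{equation}\label{tightn}
\lim_{V,\Lambda\to\infty}\ \sup_n\sup_{t\geq\tau_0}\Big(\|u^n(t)\|_{L^2(|x|\geq Vt)}+\|P_{>\Lambda}u^n(t)\|_{L^2}\Big)=0.
\end{equation}

By \eqref{short}, \eqref{tightn}, and the Kolmogorov--Riesz criterion, the set $\{u^n(t):n\geq1,\ 0\leq t\leq T\}$ is precompact in $L^2$. On such a set the weak and strong topologies agree, so \eqref{weak} gives equicontinuity in time. The Arzel\`a--Ascoli theorem now yields precompactness in $C([0,T];L^2)$.

Let $u$ be a limit. Strong convergence gives mass conservation and \eqref{tight}. Interpolating with \eqref{kato4} shows that $(u^n)^p\to u^p$ in $L^1([0,T]\times\R;(1+|x|)^{-3}dx\,dt)$, so $u$ solves the equation. The bounds \eqref{energy} and \eqref{dissipation} pass to $u$ by weak lower semicontinuity.
\end{proof}

From now on, $u$ is such a limit and we pass to the corresponding subsequence. The estimate \eqref{dissipation} shows that $u$ is nearly outgoing at most times. Lemma \ref{speed} allows us to bridge the remaining times, even though we have no control of the amplitude of $u$ outside the cone.

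\begin{proposition}[Spacetime bounds]\label{cone}
Fix $V\geq1$, and let $\Omega_T=\{(t,x):T\leq t\leq2T,\ x\geq-Vt\}$. Then
\[
\lim_{T\to\infty}\|u\|_{L^\infty(\Omega_T)}=0\qquad\text{and}\qquad\limsup_{T\to\infty}\|u\|_{L^8(\Omega_T)}\lesssim_{V,A}1.
\]
\end{proposition}

\begin{proof}
Constants in this proof may depend on $V$ and $A$, and $o(1)$ refers to $T\to\infty$. Let $\chi$ increase smoothly from $0$ on $(-\infty,-5]$ to $1$ on $[-4,\infty)$. By \eqref{energy}, there is $B\geq1$ such that, for all $T\geq2$, $t\in[\frac T2,2T]$, and $n$,
\begin{equation}\label{B}
\|u^n(t)\|_{H^1(x\geq-5VT)}+\|u^n(t)\|_{L^\infty(x\geq-5VT)}+\big\|\chi\big(\tfrac x{VT}\big)u^n(t)\big\|_{H^1}\leq B.
\end{equation}
The same bound holds for $u$. With $C_B$ as in Lemma \ref{speed}, fix an integer $N\geq2\vee4C_B$, and divide $[T,2T]$ into $N$ intervals $I=[t',t'+\frac TN]$. As $N$ does not depend on $T$, it suffices to treat one such $I$.

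\emph{Step 1: an outgoing time.} By \eqref{dissipation}, there is $t_0\in[t'-\frac TN,t']$ such that
\[
\int_{|x|\leq10Vt_0}D(t_0)^2\,dx\leq 4N\int_{T/2}^\infty\int_{|x|\leq10Vt}D^2\,dx\,\frac{dt}t=o(1).
\]
Let $\phi=\chi(\frac x{VT})u(t_0)$, and split $\phi=\phi_1+\phi_2$ with $\phi_1=\chi(-\frac x{VT})\phi$.

The function $\phi_1$ is supported in $|x|\leq5VT\leq10Vt_0$. Derivatives of the cutoffs are $O(T^{-1})$, so $\phi_1\in H^2$ and $\|3\phi_1''-\frac x{t_0}\phi_1\|_{L^2}=o(1)$. Thus Lemma \ref{outgoing} applies to $\phi_1$.

The function $\phi_2$ is supported in $x\geq4VT$. It is bounded in $H^1$, and $\|\phi_2\|_{L^2}=o(1)$ by \eqref{kato3}. Since $U(t)$ preserves both norms, the inequality $\|f\|_{L^\infty}^2\lesssim\|f\|_{L^2}\|f_x\|_{L^2}$ controls its evolution. Altogether, there is $0<\delta_T=o(1)$ with
\[
\sup_{t\geq t_0}\|U(t-t_0)\phi\|_{L^\infty}\leq\delta_T.
\]

\emph{Step 2: comparison.} Let $v^n$ be the Schwartz solution with $v^n(t_0)=\chi(\frac x{VT})u^n(t_0)$. These data converge to $\phi$ in $L^2$ and are bounded by $B$ in $H^1$. For large $n$, their Airy evolutions are therefore bounded by $2\delta_T$ for $t\geq t_0$. If $T$ is large, Lemma \ref{small} gives, on $[t_0,\infty)\times\R$,
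\begin{equation}\label{vn}
\|v^n\|_{L^\infty_{t,x}}\leq4\delta_T\leq B,\qquad\|v^n\|_{L^\infty_tH^1_x}+\|v^n\|_{L^8_{t,x}}\lesssim1.
\end{equation}

Now $u^n(t_0)=v^n(t_0)$ for $x\geq-4VT$, and $t-t_0\leq\frac{2T}N$ for $t\in I$. Lemma \ref{speed} with $x_0=-4VT$ and $d=VT$ yields
\[
\sup_{t\in I}\|u^n(t)-v^n(t)\|_{L^2(x\geq-3VT)}^2\leq\exp(-T/2).
\]
Interpolating with \eqref{B} and \eqref{vn}, we see that $u^n-v^n$ is $o(1)$ in both $L^\infty$ and $L^8$ on $I\times[-3VT,\infty)$. This set contains the part of $\Omega_T$ over $I$. We conclude by using \eqref{vn} and letting $n\to\infty$.
\end{proof}

\section{Proof of scattering}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{compact} and \ref{cone}, only (iii) remains. Fix $\eps>0$. By \eqref{tight}, we may choose $V,\Lambda\geq1$ so that
\[
\|u(t)\|_{L^2(|x|\geq Vt)}+\|P_{>\Lambda}u(t)\|_{L^2}\leq\eps\qquad\text{for all }t\geq1.
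\]
Constants may now depend on $V$, $\Lambda$, and $A$. For large $t_1$, define
\[
h=\mathbf 1_{|x|\leq Vt_1}u(t_1),\qquad\psi(t)=U(t-t_1)P_{\leq\Lambda}h.
\]
Then $\psi(t)$ is Schwartz, $\|u(t_1)-\psi(t_1)\|_{L^2}\leq\eps$, and $\|h\|_{L^1}\lesssim t_1^{1/2}$. Testing the equation for $u^n$ against $\psi$ and passing to the limit gives
\[
\langle u(t),\psi(t)\rangle-\langle u(t_1),\psi(t_1)\rangle=-\int_{t_1}^t\!\int u^p\psi_x\,dx\,dt'.
\]
Both $u$ and $\psi$ conserve mass, so for $t\geq t_1$,
\begin{equation}\label{cook}
\|u(t)-\psi(t)\|_{L^2}^2\leq\eps^2+2\int_{t_1}^\infty\!\!\int|u|^p|\psi_x|\,dx\,dt'.
\end{equation}
We claim that the integral tends to zero as $t_1\to\infty$. Let $V'=2V+48\Lambda^2$.

First consider $x\leq-V't$. If $|x'|\leq Vt_1$, then $x-x'\leq\frac x2\leq-24\Lambda^2t$, whereas the group speed on the Fourier support of $\psi$ is at most $12\Lambda^2$. Nonstationary phase gives $|\psi_x|\lesssim|x|^{-11}\|h\|_{L^1}\lesssim|x|^{-10}$. Since $|u|^p\lesssim\rho+e$, the bound \eqref{energy} shows that $\int_{x\geq-R}|u(t)|^p\,dx\lesssim R$ for $R\geq t\geq1$. This region therefore contributes $O(\int_{t_1}^\infty t^{-9}\,dt)$.

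Next consider $x\geq-V't$. Let $\Omega^m$ be the part of this region with $2^mt_1\leq t\leq2^{m+1}t_1$, for $m\geq0$. By Bernstein's inequality when $m=0$, and by \eqref{disp} with $\alpha=\frac12$ when $m\geq1$, we have $\|\psi_x\|_{L^\infty(\Omega^m)}\lesssim2^{-\frac m2}$. By \eqref{strich}, $\|\psi_x\|_{L^6_{t,x}}\lesssim1$. Hence $\|\psi_x\|_{L^7(\Omega^m)}\lesssim2^{-\frac m{14}}$, and H\"older's inequality gives
\[
\iint_{\Omega^m}|u|^p|\psi_x|\,dx\,dt\lesssim2^{-\frac m{14}}\,\|u\|_{L^8(\Omega^m)}^{\frac{48}7}\,\|u\|_{L^\infty(\Omega^m)}^{p-\frac{48}7}.
\]
As $p\geq7>\frac{48}7$, Proposition \ref{cone} with $V'$ in place of $V$ shows that the sum over $m$ tends to zero as $t_1\to\infty$. This proves the claim.

By \eqref{cook}, for $t_1$ large we have $\|U(-t)u(t)-U(-t_1)\psi(t_1)\|_{L^2}\leq2\eps$ for all $t\geq t_1$. Thus $U(-t)u(t)$ is Cauchy in $L^2$ as $t\to\infty$, which proves (iii).
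\end{proof}

\section{Proof of dispersive decay}
In this section we prove Theorem \ref{critical}; we write $s=s_k\in(0,\frac12)$. The point is that \eqref{ap1} propagates the critical frequency envelope of the data for all time.

An {\em envelope} is a positive sequence $c=(c_\lambda)\in\ell^2(2^{\mathbb Z})$ with $c_\nu\leq(\frac\nu\lambda\vee\frac\lambda\nu)^{\frac s2}c_\lambda$. We say that $f$ {\em lies under} $c$ if $\lambda^s\|P_\lambda f\|_{L^2}\leq c_\lambda$ for all $\lambda$. We need the critical local theory of \cite{KPV93} in the following form.

\begin{lemma}[Local theory]\label{local}
Let $u$ be a Schwartz solution such that $u(t_0)$ lies under an envelope $c$, and let $I$ be an interval with left endpoint $t_0$. If $\|U(t-t_0)u(t_0)\|_{S(I)}\leq\eta$ with $\eta$ sufficiently small in terms of $\|c\|_{\ell^2}$, then
\[
\|u\|_{S(I)}\leq2\eta,\qquad\lambda^s\|u_\lambda\|_{X(I)}\lesssim c_\lambda,\qquad\|u\|_{X(I)}\lesssim\|u(t_0)\|_{L^2}.
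\]
Consequently, $\|u\|_{L^{p+1}_{t,x}(I)}+\|u\|_{L^p_tL^{2p}_x(I)}\lesssim\|u(t_0)\|_{L^2}+\|c\|_{\ell^2}$.
\end{lemma}

\begin{proof}
We may assume that $I$ is compact, so that all norms below are finite. By H\"older's inequality,
\begin{equation}\label{holder}
\|f^kg\|_{L^1_xL^2_t}\leq\|f\|_S^k\|g\|_{L^5_xL^{10}_t}.
\end{equation}
For a small dyadic constant $\gamma=\gamma(k)$, we have $P_\lambda[(P_{\leq\gamma\lambda}u)^p]=0$. Hence
\[
\|P_\lambda(u^p)\|_{L^1_xL^2_t}\lesssim\|u\|_S^k\sum_{\nu>\gamma\lambda}\|u_\nu\|_X\lesssim\|u\|_S^k\,\Theta\,\lambda^{-s}c_\lambda,\qquad\Theta:=\sup_\nu\frac{\nu^s\|u_\nu\|_X}{c_\nu}.
\]
The Littlewood--Paley inequality in mixed norms \cite{BCP} and Minkowski's inequality give $\|f\|_S^2\lesssim\sum_\lambda\|f_\lambda\|_S^2\lesssim\sum_\lambda\lambda^{2s}\|f_\lambda\|_X^2$. By Lemma \ref{linear}, it follows that
\[
\Theta\lesssim1+\|u\|_S^k\Theta,\qquad\|u\|_S\leq\eta+C\|u\|_S^k\Theta\|c\|_{\ell^2}.
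\]
A continuity argument gives the first two bounds, and then \eqref{holder} gives the third. The last assertion follows from \eqref{bern}, because $\frac12-\frac4{p+1}$ and $\frac12-\frac7{2p}$ both lie in $[0,s)$.
\end{proof}

If $f$ lies under $c$ and $\Lambda\geq1$, then \eqref{back} with $q=4$ and Bernstein's inequality give
\begin{equation}\label{time}
\|U(t)f\|_{S([0,\tau])}\lesssim\Big(\sum_{\lambda>\Lambda}c_\lambda^2\Big)^{\frac12}+C_\Lambda\tau^{\frac2{5k}}\|f\|_{L^2}.
\end{equation}
So Lemma \ref{local} applies on intervals whose length depends only on the envelope and the mass.

\begin{proof}[Proof of Theorem \ref{critical}]
By the symmetry $u(t,x)\mapsto u(-t,-x)$, it suffices to consider $t\geq0$. Uniqueness follows from Lemma \ref{linear} and \eqref{holder}, applied to the difference of two solutions on intervals where their $S$ norms are small.

Choose Schwartz solutions $u^n$ whose data are within $2^{-n}$ of $u_0$ in $H^s\cap L^2(|x|\,dx)$, and also in $L^2(x^2\,dx)$ if $xu_0\in L^2$. They form a regularization of $u_0$, and all the data lie under one envelope $c$. Constants may now depend on $u_0$, but not on $n$. We omit the index $n$ from $\rho$, $e$, and $\cK_V$.

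\emph{Step 1: a global envelope.} By \eqref{time}, Lemma \ref{local} applies to every $u^n$ on a fixed interval $[0,\tau]$ with $\tau\leq1$. Let $\lambda$ be large and $R\sim\lambda^2$. Using the $L^\infty_tL^2_x$ norm for $\nu\leq\lambda$ and the $L^\infty_xL^2_t$ norm for $\nu>\lambda$, we find
\[
R^{-\frac12}\|\partial_xu^n\|_{L^2([0,\tau]\times[-2R,2R])}\lesssim\sum_\nu\Big(1\wedge\frac\nu\lambda\Big)\nu^{-s}c_\nu\lesssim\lambda^{-s}c_\lambda.
\]
Together with the $L^{p+1}_{t,x}$ bound, this gives
\[
\frac1R\int_0^\tau\!\!\int_{|x|\leq2R}e\,dx\,dt\lesssim\lambda^{-2s}c_\lambda^2+\lambda^{-2}.
\]
Next apply the mass identity \eqref{laws} with a weight that decreases from $1$ on $(-\infty,-\frac R2]$ to $0$ on $[-\frac R4,\infty)$. For $t\leq\tau$, it gives
\[
\int_{x\leq-R/2}\rho(t)\,dx\lesssim\frac1R\int|x|\rho(0)\,dx+\frac1R\int_0^\tau\!\!\int_{|x|\leq2R}e\,dx\,dt+R^{-3}\lesssim\lambda^{-2s}c_\lambda^2+\lambda^{-2}.
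\]
By \eqref{ap1}, the same quantity bounds $\sup_{t\geq\tau}\cK_V(t)$ for $V\sim\lambda^2$. Then \eqref{tail}, together with Lemma \ref{local} on $[0,\tau]$, shows that for large $\lambda$,
\[
\sup_n\sup_{t\geq0}\lambda^s\|P_\lambda u^n(t)\|_{L^2}\lesssim c_\lambda+\lambda^{s-1}.
\]
For the remaining $\lambda$, mass conservation bounds the left side by $C\lambda^s$. We conclude that all $u^n(t)$, for $n\geq1$ and $t\geq0$, lie under a single envelope $c'$.

\emph{Step 2: existence and scattering.} By Theorem \ref{main}, a subsequence converges in $C([0,T];L^2)$ for all $T$ to a solution $u$ with $U(-t)u(t)\to u_+$ in $L^2$. The envelope $c'$ upgrades both limits to $H^s$. In particular,
\[
\|U(t-T)u(T)\|_{S([T,\infty))}\to0\qquad\text{as }T\to\infty.
\]
Hence, for a fixed large $T$ and all large $n$, Lemma \ref{local} applies to $u^n$ on $[T,\infty)$. By \eqref{time}, it also applies on each interval of a fixed finite partition of $[0,T]$. Thus $[0,\infty)$ splits into finitely many intervals, independent of $n$, on which $\|u^n\|_S$ is as small as we wish. Moreover,
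\begin{equation}\label{global}
\|u^n\|_{S([0,\infty))}+\|u^n\|_{X([0,\infty))}+\|(u^n)^p\|_{L^1_tL^2_x([0,\infty))}\lesssim1.
\end{equation}
Letting $n\to\infty$ proves the first part of the theorem.

\emph{Step 3: pointwise decay.} Suppose that $xu_0\in L^2$, and write $v=u^n$ for $n$ large. The function $z=J_tv+3tv^p$ satisfies $z_x=v+xv_x+3tv_t$, and so
\[
z_t+z_{xxx}=pv^kz_x+(3-p)v^p,\qquad z(0)=xv(0).
\]
By H\"older's inequality, $\|v^kz_x\|_{L^{5/4}_xL^{10/9}_t}\leq\|v\|_S^k\|z_x\|_{L^\infty_xL^2_t}$. Applying Lemma \ref{linear} on each interval from Step 2 and using \eqref{global}, we obtain $\sup_{t\geq0}\|z(t)\|_{L^2}\lesssim1$.

Let $y(t)=\|J_tv(t)\|_{L^2}$. By \eqref{disp} and the inequality $\|f\|_{L^1}^2\lesssim\|f\|_{L^2}\|xf\|_{L^2}$ applied to $f=U(-t)v(t)$,
\begin{equation}\label{ks}
\|v(t)\|_{L^\infty}\lesssim t^{-\frac13}y(t)^{\frac12}.
\end{equation}
Therefore
\begin{equation}\label{boot}
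y(t)\leq\|z(t)\|_{L^2}+3t\|v(t)^p\|_{L^2}\leq C_0+C_0\,t^{1-\frac k3}y(t)^{\frac k2}.
\end{equation}
By \eqref{global}, every interval $[T,2T]$ contains a time at which $t\|v(t)^p\|_{L^2}\lesssim1$. After enlarging $C_0$ independently of $T$ and $n$, we have $y\leq C_0$ at that time. Since $k\geq6$, if $T$ is large enough, \eqref{boot} and the continuity of $y$ show that $y(t)\leq2C_0$ for all $t\geq2T$. Inserting this into \eqref{ks} and letting $n\to\infty$ completes the proof of Theorem \ref{critical}.
\end{proof}

\end{document}
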